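\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[linesnumbered,ruled]{algorithm2e}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\M}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\epsilon}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\Err}{\mathrm{Err}}
\newcommand{\one}{\mathbf{1}}

\title{An $\widetilde{O}(n^{3/5})$ Round Parallel Algorithm for Matroid Intersection}
\author{Claude}
\date{Autonomous unpublished manuscript}

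\begin{document}
\maketitle

\begin{abstract}
Given independence oracles for two matroids on $n$ elements, how many rounds of polynomially many queries does it take to find a largest common independent set? For one matroid, the answer is now known to be $\widetilde\Theta(n^{1/3})$. For two matroids, the best bound is $\tO(n^{7/9})$, due to Khanna, Putterman, and Song. Even with the stronger rank oracle, the best published bound is the $O(n^{2/3})$ of Blikstad and Tu.

We give a randomized algorithm that solves matroid intersection exactly in $\tO(n^{3/5})$ rounds of independence queries. It has three components:
\begin{enumerate}
\item An accelerated method that finds a fractional solution with additive error $d$ in $\tO(n/d)$ iterations, where the known auction algorithm needs $(n/d)^2$.
\item A compression step that keeps every basis computation of this method inside a minor of rank $\tO(d)$, so that an iteration costs $\tO(d^{1/3})$ rounds instead of $\tO(n^{1/3})$.
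\item A splitting theorem that uses fractional solutions to cut an instance into two independent halves with small loss. Applied recursively, it produces an integral solution with polylogarithmic overhead.
\end{enumerate}
\end{abstract}

\tableofcontents

\section{Introduction}

The \emph{adaptive complexity} of a problem is the number of rounds needed to solve it when a round may contain polynomially many oracle queries. Karp, Upfal, and Wigderson~\cite{KUW88} asked for the adaptive complexity of finding a basis of an $n$-element matroid with an independence oracle, and placed it between $\widetilde\Omega(n^{1/3})$ and $O(\sqrt n)$. Khanna, Putterman, and Song lowered the upper bound to $\tO(n^{7/15})$~\cite{KPS25}, then to $\tO(n^{3/7})$~\cite{KPS26a}, and finally to $\tO(n^{1/3})$~\cite{KPS26b}. The question for one matroid is therefore settled up to logarithmic factors.

Each of those papers draws a consequence for \emph{matroid intersection}: given two matroids on the same ground set, find a largest set that is independent in both. This problem contains bipartite matching, arborescences, and the packing of spanning trees, and its adaptive complexity is far from understood.

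\begin{quote}
\emph{How many rounds of polynomially many independence queries are needed to solve matroid intersection?}
\end{quote}

Blikstad~\cite{Bli22} gave the first sublinear bound, $O(n^{7/8})$, and Blikstad and Tu~\cite{BT25} improved it to $O(n^{5/6})$. The three basis algorithms above, used inside the algorithm of~\cite{BT25}, give the exponents $37/45$, $17/21$, and $7/9$. Since the last basis algorithm is nearly optimal, this route has reached its end. The best lower bound is $\widetilde\Omega(n^{1/3})$, and it holds even for rank queries~\cite{CCK21}.

\paragraph{Our Contributions.} We replace the reduction itself.

\begin{theorem}\label{thm:main}
There is a randomized algorithm that, given independence oracles for any two matroids on $n$ elements, finds a maximum common independent set with high probability, using $\tO(n^{3/5})$ rounds of polynomially many queries.
\end{theorem}

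This lowers the exponent from $7/9\approx0.778$ to $0.6$. It is also below the $O(n^{2/3})$ rounds that~\cite{BT25} obtain with a \emph{rank} oracle. The theorem does not close the gap to the lower bound: the exponent is now known to lie in $[1/3,3/5]$.

We use basis finding as a black box. A basis algorithm with exponent $\gamma$ gives an intersection algorithm with exponent $1/(2-\gamma)$ (Remark~\ref{rem:gamma}), whereas the reduction of~\cite{BT25} gives $(2+\gamma)/3$. For instance, the $\tO(n^{3/7})$ algorithm of~\cite{KPS26a} already yields $\tO(n^{7/11})$ rounds.

\paragraph{Applications.} The union of $k$ matroids reduces to intersecting their direct sum with a partition matroid on $kn$ elements. This gives the following.

\begin{corollary}
Given independence oracles for $k\le n$ matroids on $n$ elements, a largest union of $k$ sets, one independent in each matroid, can be found with high probability in $\tO((kn)^{3/5})$ rounds. In particular, this many rounds suffice to find $k$ disjoint bases of a matroid whenever they exist.
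\end{corollary}

\subsection{Prior Work}

\paragraph{Approximate, then augment.} One round of queries builds the exchange graph of a common independent set, and so increases its size by one. It therefore suffices to come within an additive $d$ of the optimum and then spend $d$ more rounds. The algorithms of~\cite{Bli22,BT25} follow this plan, and so does ours.

\paragraph{The auction of~\cite{BT25}.} Building on~\cite{FZ95,SI95}, Blikstad and Tu keep a weight vector and a maximum-weight basis for each matroid. In each iteration they adjust the weights of the elements that lie in the first basis but not in the second. They reach additive error $d$ after $O((n/d)^2)$ iterations. With the basis algorithm of~\cite{KPS26b}, the total is
\[
\tO\bigl((n/d)^2\cdot n^{1/3}+d\bigr)
\]
rounds, and the best choice of $d$ gives $\tO(n^{7/9})$.

\paragraph{Continuous methods.} Chakrabarty, Lee, Sidford, Singla, and Wong~\cite{CLS19} find approximate fractional solutions by the Frank--Wolfe method, with the same quadratic number of iterations. Blikstad and Tu point out that such solutions did not lead to exact parallel algorithms, because no efficient rounding algorithm was known. Random smoothing and acceleration~\cite{Nes83,DBW12} have been used for parallel submodular minimization~\cite{CGJS23}, and acceleration has been used for approximate maximum flow~\cite{LRS13}.

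\subsection{Our New Algorithm}

Suppose we hold a common independent set $I$ that is $d$ short of optimal. It helps to picture the missing augmentations as a flow of value $d$ that passes through about $n/d$ levels. We recover most of this flow in $\tO((n/d)\cdot d^{1/3})$ rounds, plus recursive calls on much smaller instances. Balancing this against $d$ gives the exponent $3/5$.

\paragraph{Acceleration.} The dual of matroid intersection gives each element a price in an interval $[0,R]$, and is evaluated by running the greedy algorithm in both matroids. We smooth it by perturbing the weights at random, as in~\cite{KV05}. Raising the weight of one element changes a greedy basis by at most one exchange, so the smoothed function has a bounded Hessian. With $R\approx n/d$, accelerated gradient descent then converges in $\tO(n/d)$ iterations.

\paragraph{Compression.} Computing each greedy basis from scratch would cost $n^{1/3}$ rounds and give only $\tO(n^{2/3})$ in total. However, a greedy basis is determined by the ranks of its prefixes $A$, and we already know the independent subset $A\cap I$. What remains is a minor of rank $r(A)-|A\cap I|$. We keep this number at $\tO(d)$ for \emph{every} prefix.

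To do so, we charge a large toll for each element that enters or leaves $I$. Every exchange then moves from a higher weight to a distinctly lower one, and exchanges that cross a given price cannot cancel each other. If many more than $d$ exchanges cross one price, then lowering all larger prices by one improves the dual by at least $d$. This can happen only $\tO(n/d)$ times.

\paragraph{Splitting.} It remains to obtain an integral solution. We cut the ground set near the median price. After passing to suitable minors, the two halves interact only through the elements whose price is close to the cut, which we call \emph{ports}. Each half induces a matroid on the ports, much as a linking system does~\cite{Sch79}. Choosing the ports well is thus another matroid intersection problem, with optimum $O(d)$.

We need to solve this new problem only to relative accuracy $1/\mathrm{polylog}(n)$, so here we can afford the auction. We have no oracle for the port matroids. Instead, we show that the fractional solver finds their greedy bases with few errors, and that the auction tolerates these errors. Once the ports are fixed, the halves are independent. After $O(\log\log n)$ levels of splitting, the pieces are small enough to be solved exactly by recursion.

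\paragraph{Organization.} Section~\ref{sec:prelim} collects the facts we use. Section~\ref{sec:dual} gives the fractional solver, and Section~\ref{sec:split} proves the splitting theorem. Section~\ref{sec:main} combines them to prove Theorem~\ref{thm:main}.

\section{Preliminaries}\label{sec:prelim}

We identify a set with its indicator vector, write $x(S)=\sum_{e\in S}x_e$, and abbreviate $\{e:w_e>t\}$ to $\{w>t\}$. For a matroid $\M$ with rank function $r$, we write $\M|A$ for the restriction to $A$. We write $\M/A$ for the contraction, in which $S$ has rank $r(S\cup A)-r(A)$. The truncation to rank $k$ keeps the independent sets of size at most $k$. If $x$ is a convex combination of bases, then $x(S)\le r(S)$ for all $S$.

\paragraph{Conventions.} From now on, $N$ is the size of the original input, which we assume is large, and $n\le N$ bounds the size of the current subproblem. The notation $\tO$ hides powers of $\log N$. A quantity is \emph{negligible} if it is at most $N^{-c}$ for a constant $c$ that we may choose as large as we like. An event holds \emph{with high probability} if it fails with negligible probability. We let $K$ be a sufficiently large constant multiple of $\log N$.

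Every matroid we query arises from an input matroid by taking minors and truncations and by adding loops and coloops. We compute a basis of each set that we contract, so each of our queries costs at most one query to the input.

\begin{fact}[Greedy Bases]\label{fact:greedy}
Given an ordering of the ground set, the elements not spanned by their predecessors form a basis $B$, and $|B\cap A|=r(A)$ for every prefix $A$. If the ordering is by decreasing weight $v$, then $B$ attains $\hat r(v):=\max_{B'}v(B')$, the maximum being over bases. For $v\ge0$ we have $\hat r(v)=\int_0^\infty r(\{v>t\})\,dt$.
\end{fact}

\begin{theorem}[Edmonds~\cite{Edm70}]\label{thm:edmonds}
Let $\M_1,\M_2$ be matroids on $E$ with rank functions $r_1,r_2$. The largest size $\nu$ of a common independent set is the minimum of the \emph{cut function} $f(S)=r_1(E\setminus S)+r_2(S)$.
\end{theorem}

\begin{fact}[Augmentation; see~\cite{BT25}]\label{fact:augment}
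Given a common independent set, one round of independence queries either finds a larger one or shows that it is maximum.
\end{fact}

\begin{theorem}[Theorem 1.1 of~\cite{KPS26b}]\label{thm:basis}
A basis of an $n$-element matroid can be found in $O(n^{1/3}\log^{1/3}n)$ rounds of $\poly(n)$ independence queries, with probability tending to one.
\end{theorem}

A basis can be verified in one round. By parallel repetition, Theorem~\ref{thm:basis} therefore holds with high probability in our sense, even when $n$ is much smaller than $N$.

\begin{definition}[Instances, Excess, Tightness]
An \emph{instance} $(\M_1,\M_2,I)$ consists of two matroids on a set $E$ and a known common independent set $I$. The \emph{excess} of $A\subseteq E$ in $\M_i$ is $g_i(A)=r_i(A)-|A\cap I|$. The instance is \emph{$D$-tight} if $g_1(E),g_2(E)\le D$.
\end{definition}

\begin{lemma}\label{lem:lowrank}
Given an instance, an index $i$, an ordering of $E$, and an integer $s\ge1$, in $\tO(s^{1/3})$ rounds we can find, with high probability, either the greedy basis of $\M_i$ or a prefix $A$ with $g_i(A)\ge s$.
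\end{lemma}

\begin{proof}
The excess of $A$ is the rank of $(\M_i|A)/(A\cap I)$. Truncate this matroid to rank $s$. Start with its elements as singleton groups. Repeatedly pair up the groups and replace the union of each pair by a basis of that union. This preserves the span, and it applies Theorem~\ref{thm:basis} only to sets of at most $2s$ elements. After $O(\log N)$ stages we know $\min\{s,g_i(A)\}$.

Do this for all prefixes in parallel. If every excess is below $s$, we know the rank of every prefix, and hence the greedy basis.
\end{proof}

\section{Solving the Dual in Minors of Small Rank}\label{sec:dual}

In this section we define a smoothed dual and show how to minimize it. We fix a $D$-tight instance on a set $E$ with $|E|\le n$ and $D\ge\sqrt n$. We also fix parameters
\[
\Lambda\ge 2K,\qquad R\ge\Lambda\cdot\max\{1,n/D\},
\]
both at most $\poly(N)$.

\subsection{The Smoothed Dual}

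A \emph{price vector} is a point $w\in[0,R]^E$. It gives the weights $w^{(1)}=R\one-w$ to $\M_1$ and $w^{(2)}=w$ to $\M_2$. For a number $\tau$ we likewise put $\tau^{(1)}=R-\tau$ and $\tau^{(2)}=\tau$. By Fact~\ref{fact:greedy} and Theorem~\ref{thm:edmonds},
\begin{equation}\label{eq:lovasz}
\hat f(w):=\hat r_1(w^{(1)})+\hat r_2(w^{(2)})=\int_0^R f(\{w>t\})\,dt\ \ge\ R\nu .
\end{equation}

\begin{definition}[Tolls]
The \emph{toll} of $e$ is $c_e=\Lambda-\xi_e$, where the $\xi_e$ are independent exponential variables of mean one. The \emph{perturbed weight} of $e$ in $\M_i$ is $w^{(i)}_e+c_e$ if $e\in I$, and $w^{(i)}_e-c_e$ otherwise. Let $B_i$ be the greedy basis of $\M_i$ for these weights, and let $x_i(w)=\E[B_i]$. Define
\[
\Psi(w)=\sum_{i=1}^2\E\Bigl[\max_{B\text{ basis of }\M_i}\ w^{(i)}(B)-c(B\triangle I)\Bigr],
\qquad F(w)=\Psi(w)+\frac{\|w\|_2^2}{2R^2}.
\]
\end{definition}

The quantity being maximized is the perturbed weight of $B$ minus $c(I)$, so $B_i$ is the maximizer. We call the tolls \emph{typical} if every $\xi_e\le K$, in which case $\Lambda/2\le c_e\le\Lambda$. Tolls are typical with high probability, and the atypical ones contribute negligibly to the expected size of any set.

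\begin{claim}\label{clm:smooth}
The function $\Psi$ is convex, and its gradient $x_2-x_1$ is $4$-Lipschitz in $\ell_2$. Moreover, $|\Psi-\hat f|\le2(\Lambda+1)n$ and $|F-\hat f|\le3\Lambda n$ on $[0,R]^E$.
\end{claim}

\begin{proof}
Each summand of $\Psi$ is an average of maxima of affine functions. As a function of $w^{(i)}$, its gradient is $x_i$.

Given the other perturbed weights, $e$ lies in $B_i$ exactly when its own perturbed weight exceeds a threshold, and this weight has density at most one. So raising $w^{(i)}_e$ by $t$ raises $x_i(e)$ by at most $t$. It raises no other coordinate of $x_i$, and $x_i(E)$ is constant. Thus $x_i$ is Lipschitz, and each column of its symmetric Jacobian has $\ell_1$-norm at most $2$. Its spectral norm is then at most $2$.

The last two bounds follow from $\E|c_e|\le\Lambda+1$ and $\|w\|_2^2\le nR^2$.
\end{proof}

The goal of this section is the following theorem. It allows a few prices to be fixed in advance, which we will need in Section~\ref{sec:oracle}.

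\begin{theorem}\label{thm:solver}
Let $J\subseteq E$ with $|J|\le D$, and let $p\in[0,R]^J$. Let $w^*$ minimize $F$ over $\Omega(p)=\{w\in[0,R]^E:w|_J=p\}$. In $\tO(R\,D^{1/3})$ rounds we can compute, with high probability, a point of $\Omega(p)$ at negligible distance from $w^*$, together with the values of $x_1,x_2$ at that point up to negligible error.
\end{theorem}

\subsection{Loads and Compression}

\begin{definition}[Loads]
Let $L_i(w,\tau)$ be the set of elements whose perturbed weight in $\M_i$ exceeds $\tau^{(i)}$. The \emph{load} of $\tau$ in $\M_i$ is $G_i(w,\tau)=\E[g_i(L_i(w,\tau))]$.
\end{definition}

We can write $L_i(w,\tau)=X\cup(I\setminus Y)$, where
\begin{equation}\label{eq:XY}
X=\{e\notin I:\ w^{(i)}_e-c_e>\tau^{(i)}\},\qquad Y=\{e\in I:\ w^{(i)}_e+c_e\le\tau^{(i)}\}.
\end{equation}
We first show that loads change slowly, and that a single sample detects a large load.

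\begin{claim}\label{clm:stable}
Let $\ell(X,Y)=g_i(X\cup(I\setminus Y))$ for $X\subseteq E\setminus I$ and $Y\subseteq I$.
\begin{enumerate}
\item The function $\ell$ is nondecreasing in both arguments.
\item If $\|w-w'\|_\infty\le1$, then $G_i(w',\tau)\le8\,G_i(w,\tau)$.
\item Fix $w$. With high probability, every real $\tau$ with $g_i(L_i(w,\tau))>D$ satisfies $1\le\tau\le R-1$ and $g_i(L_i(w,\tau))\le 8\,G_i(w,\tau)+\sqrt{Kn}$.
\end{enumerate}
\end{claim}

\begin{proof}
We have $\ell(X,Y)=r_i(X\cup(I\setminus Y))-|I\setminus Y|$. In each argument separately, this is nonnegative, nondecreasing, and submodular, and one element changes it by at most one. This includes item 1.

Elements join the sets in~\eqref{eq:XY} independently, with probabilities $\min\{1,\exp(\pm(w_e^{(i)}-\tau^{(i)})-\Lambda)\}$. A unit shift changes each probability by a factor of at most $\exp(1)$. For a nonnegative monotone submodular function of a product-distributed set, multiplying the probabilities by at most $\lambda\ge1$ multiplies the expectation by at most $\lambda$. This holds because the multilinear extension is monotone and is concave along nonnegative directions~\cite{CCPV11}. Applying it to $X$ and then to $Y$ gives item 2, as $\exp(2)<8$.

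For item 3, assume the tolls are typical. If $\tau^{(i)}<1$, then $Y=\emptyset$ and the excess is at most $g_i(E)\le D$. If $\tau^{(i)}>R-1$, then $X=\emptyset$ and the excess is zero. Otherwise $\tau^{(i)}\in[j,j+1]$ for an integer $0\le j\le R$. The excess is then at most $\ell(X',Y')$, where $X'$ uses the threshold $j$ and $Y'$ uses the threshold $j+1$. As above, $\E[\ell(X',Y')]\le8\,G_i(w,\tau)$. By McDiarmid's inequality~\cite{McD89}, $\ell(X',Y')$ exceeds its mean by $\sqrt{Kn}$ with probability at most $\exp(-2K)$. A union bound over $j$ finishes the proof.
\end{proof}

The next claim is the reason for the tolls. It shows that all exchanges across a price threshold contribute to the gradient with the same sign.

\begin{claim}\label{clm:cross}
Suppose $\{w>\tau+1\}\subseteq S\subseteq\{w>\tau-1\}$. Put $S^{(1)}=E\setminus S$ and $S^{(2)}=S$, and write $L_i=L_i(w,\tau)$. Then
\[
\sum_{i=1}^2\Bigl(G_i(w,\tau)+\E\bigl|(B_i\triangle I)\cap(S^{(i)}\triangle L_i)\bigr|\Bigr)\ \le\ (x_2-x_1)(S)+D+1 .
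\]
\end{claim}

\begin{proof}
Typical tolls exceed one, so the sets in~\eqref{eq:XY} satisfy $X\subseteq S^{(i)}$ and $Y\cap S^{(i)}=\emptyset$. Hence $S^{(i)}\setminus L_i$ is disjoint from $I$, and $L_i\setminus S^{(i)}$ is contained in $I$. Since $L_i$ is a prefix, $(B_i-I)(L_i)=g_i(L_i)$. Therefore
\[
(B_i-I)(S^{(i)})=g_i(L_i)+\bigl|(B_i\triangle I)\cap(S^{(i)}\triangle L_i)\bigr| .
\]
Take expectations and sum over $i$. The left side becomes $(x_2-x_1)(S)+g_1(E)$, and the atypical tolls contribute less than one.
\end{proof}

\begin{lemma}[Compression]\label{lem:compress}
Let $w\in\Omega(p)$ and $\tau\ge1$, and suppose $G_i(w,\tau)\ge32D$ for some $i$. Let $w'$ be obtained from $w$ by subtracting one from each coordinate in $\{w>\tau\}\setminus J$. Then $w'\in\Omega(p)$ and $F(w')\le F(w)-D$.
\end{lemma}

\begin{proof}
Since $\tau\ge1$, all prices stay nonnegative, and the quadratic term of $F$ does not increase. Let $S=\{w>\tau\}$. At every point of the segment from $w$ to $w'$, the set $S$ meets the hypothesis of Claim~\ref{clm:cross}, and the load of $\tau$ in $\M_i$ is at least $4D$ by Claim~\ref{clm:stable}. So at every such point,
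\[
(x_2-x_1)(S\setminus J)\ \ge\ 4D-(D+1)-|J|\ \ge\ D .
\]
The left side is the rate at which $\Psi$ decreases along the segment.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:solver}}

Algorithm~\ref{alg:dual} interleaves compression steps with Nesterov's accelerated method~\cite{Nes83}, in the form given by Auslender and Teboulle~\cite{AT06}. Write $\mu=1/R^2$ and $\psi(w)=\frac\mu2\|w\|_2^2$, so that $F=\Psi+\psi$.

\begin{algorithm}[H]
\caption{SolveDual$(\M_1,\M_2,I,p)$}\label{alg:dual}
$\theta\gets1/(2R)$ and $s\gets\lceil2048D+\sqrt{Kn}\,\rceil$.\\
$w,z\gets$ the point equal to $p$ on $J$ and to $0$ elsewhere.\\
\While{fewer than $\Theta(R\log N)$ gradient steps have been made}{
 $\tilde w\gets(1-\theta)w+\theta z$.\\
 For $\poly(N)$ fresh toll vectors and $i=1,2$, in parallel, apply Lemma~\ref{lem:lowrank} to $\M_i$, ordered by the perturbed weights at $\tilde w$.\\
 \eIf{some call returns a prefix $L_i(\tilde w,\tau)$ of excess at least $s$}{
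  Subtract one from $w$ on $\{w>\tau\}\setminus J$. \tcp{compression step}
 }{
  Let $\tilde x_i$ be the average of the bases found in $\M_i$. \tcp{gradient step}
  $z\gets\arg\min_{v\in\Omega(p)}\ (\tilde x_2-\tilde x_1)\cdot v+\psi(v)+2\theta\|v-z\|_2^2$.\\
  $w\gets(1-\theta)w+\theta z$.
 }
}
\Return the last values of $\tilde w,\tilde x_1,\tilde x_2$.
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:solver}]
Since $D\ge\sqrt n$, we have $s=\tO(D)$, so an iteration takes $\tO(D^{1/3})$ rounds. We assume that Lemma~\ref{lem:lowrank} and Claim~\ref{clm:stable}(3) never fail, and that each $\tilde x_i$ is within negligible distance of $x_i(\tilde w)$. All of this holds with high probability. We track the nonnegative potential
\[
\mathcal E=F(w)-F(w^*)+\tfrac\mu2(1+\theta)\|z-w^*\|_2^2 .
\]

\emph{Initial value.} At the starting point, the level sets in~\eqref{eq:lovasz} lie in $J$, so $\hat f(w)\le R(r_1(E)+|J|)\le R(|I|+2D)$. Also $\hat f(w^*)\ge R|I|$. By Claim~\ref{clm:smooth}, $\mathcal E\le2DR+6\Lambda n+n\le9DR$.

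\emph{Compression steps.} By Claim~\ref{clm:stable}(3), the threshold found satisfies $\tau\ge1$ and $G_i(\tilde w,\tau)\ge256D$. Since $\|\tilde w-w\|_\infty\le\theta R\le1$, Claim~\ref{clm:stable}(2) gives $G_i(w,\tau)\ge32D$. By Lemma~\ref{lem:compress}, $\mathcal E$ drops by at least $D$.

\emph{Gradient steps.} Let $w',z'$ be the new iterates, and let $\Psi_{\rm lin}\le\Psi$ be the linearization of $\Psi$ at $\tilde w$. Since $w'-\tilde w=\theta(z'-z)$, smoothness and convexity give
\[
F(w')\le(1-\theta)F(w)+\theta\bigl(\Psi_{\rm lin}(z')+\psi(z')+2\theta\|z'-z\|_2^2\bigr).
\]
The function that $z'$ minimizes is $(4\theta+\mu)$-strongly convex. Comparing $z'$ with $w^*$, we get
\[
\Psi_{\rm lin}(z')+\psi(z')+2\theta\|z'-z\|_2^2\le F(w^*)+2\theta\|w^*-z\|_2^2-\bigl(2\theta+\tfrac\mu2\bigr)\|w^*-z'\|_2^2+\zeta ,
\]
where the negligible term $\zeta$ accounts for the error in $\tilde x_1,\tilde x_2$. As $2\theta^2=\mu/2$, the new potential is at most $\mathcal E/(1+\theta)+\theta\zeta$.

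It follows that there are $O(R)$ compression steps, and that $\mathcal E$ is negligible after $O(R\log N)$ gradient steps. Since $F$ is $\mu$-strongly convex, $w$ and $z$ are then at negligible distance from $w^*$, and so is the next $\tilde w$.
\end{proof}

\section{Splitting an Instance}\label{sec:split}

We now use the fractional solver to make integral decisions. This section proves the following theorem.

\begin{theorem}\label{thm:split}
There is an absolute constant $c_0\ge1$ with the following property. Suppose we are given a $D$-tight instance on $E$ with optimum $\nu$, where $|E|\le n$ and $\sqrt n\le D\le n$, and a number $\eps\in[1/N,1]$. In $\poly(K/\eps)\cdot nD^{-2/3}$ rounds we can find a partition $E=V_1\cup P\cup V_2$ with $|V_i|\le|E|/2$, a set $Q\subseteq P$, and an instance on each $V_i$. With probability at least $1-\eps$:
\begin{enumerate}
\item Both new instances are $c_0D$-tight.
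\item If $I_1,I_2$ are any common independent sets of the new instances, then $Q\cup I_1\cup I_2$ is a common independent set of the original one.
\item The optima $\nu_1,\nu_2$ of the new instances satisfy $|Q|+\nu_1+\nu_2\ge\nu-\eps D$.
\end{enumerate}
\end{theorem}

Throughout the section, $\delta=\eps^2D/C$ for a large constant $C$, and $\{i,j\}=\{1,2\}$. The constants hidden in $O(D)$ and $O(\delta)$ do not depend on $C$.

\subsection{Finding a Separator}

Apply Theorem~\ref{thm:solver} with $J=\emptyset$, $\Lambda=2KD/\delta$, and $R=\Lambda n/\delta$. Let $w$ be the point it returns. Put $x_i=x_i(w)$, and let $y=\min(x_1,x_2)$ coordinatewise. Let $\tau_0$ be a median of the prices, and draw $\tau$ uniformly from $[\tau_0-\Lambda,\tau_0+\Lambda]$. Define
\[
V_1=\{w<\tau-\Lambda\},\qquad V_2=\{w>\tau+\Lambda\},\qquad P=E\setminus(V_1\cup V_2).
\]
Then $|V_i|\le|E|/2$. The elements of $P$ are the \emph{ports}. We write
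\[
P^+=P\cap I,\qquad P^-=P\setminus I,\qquad A_i=V_i\cup P^+,\qquad \sigma_i=r_i(A_i)-x_i(A_i)\ge0 .
\]
Note that $E\setminus A_j=V_i\cup P^-$.

\begin{lemma}\label{lem:separator}
If the solver succeeds, then:
\begin{enumerate}
\item $y(E)\ge\nu-6\delta$.
\item $g_i(A_i)\le5D$, and $\sum_{e\in P}|x_i(e)-I(e)|=O(D)$.
\item $\E_\tau[\sigma_i]=O(\delta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider first the exact minimizer $w^*$, with marginals $x_1^*,x_2^*$ and their minimum $y^*$. By optimality, $w^*_e>0$ implies $x^*_2(e)\le x^*_1(e)$, and $w_e^*<R$ implies $x^*_1(e)-x^*_2(e)\le1/R$. Hence
\[
(R-w^*_e)\,x^*_1(e)+w^*_e\,x^*_2(e)\le R\,y^*_e+1
\]
for every $e$. The sum of the left sides differs from $\Psi(w^*)$ by the expected tolls, which are at most $2(\Lambda+1)n$ in absolute value. With~\eqref{eq:lovasz} and Claim~\ref{clm:smooth}, this gives $R\nu\le R\,y^*(E)+5\Lambda n$. Item 1 follows because $w$ is at negligible distance from $w^*$.

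Consequently $\|x_1-x_2\|_1=r_1(E)+r_2(E)-2y(E)\le2D+12\delta\le3D$. So for every real threshold $t$ and $S=\{w>t\}$, the right side of Claim~\ref{clm:cross} is at most $5D$. In particular, every load is at most $5D$.

For typical tolls, an element with price in the open interval $(t,t+\Lambda/2)$ lies in $S^{(i)}\triangle L_i$ for at least one of the two thresholds $t$ and $t+\Lambda/2$. So Claim~\ref{clm:cross} also bounds the expected number of such elements in $B_i\triangle I$. Covering $W=\{e:|w_e-\tau_0|\le2\Lambda\}$ by a constant number of these intervals, we get
\begin{equation}\label{eq:band}
\E\bigl|(B_i\triangle I)\cap W\bigr|=O(D).
\end{equation}
Since $P\subseteq W$, this proves the second half of item 2.

Almost surely, $A_i$ is the set that $L_i=L_i(w,\tau)$ would be if every $\xi_e$ were zero. Positive values of $\xi_e$ only enlarge the sets $X,Y$ in~\eqref{eq:XY}. So $g_i(A_i)\le g_i(L_i)$ by Claim~\ref{clm:stable}(1). Taking expectations proves the first half of item 2. Moreover,
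\[
r_i(A_i)-|B_i\cap A_i|\ \le\ (B_i-I)(L_i)-(B_i-I)(A_i)\ \le\ \bigl|(B_i\triangle I)\cap(L_i\triangle A_i)\bigr| .
\]
Fix typical tolls, which determine $B_i$. An element $e$ lies in $L_i\triangle A_i$ only if $e\in W$ and $\tau$ falls in a particular interval of length $\xi_e\le K$. This has probability at most $K/(2\Lambda)$. By~\eqref{eq:band}, $\E_\tau[\sigma_i]=O(DK/\Lambda)=O(\delta)$.
\end{proof}

\subsection{The Port Matroids}

We replace $\M_i$ by the direct sum $\M_i'=(\M_i|A_i)\oplus(\M_i/A_i)$, whose independent sets are independent in $\M_i$. \emph{Side $i$} consists of $\M_i|A_i$, on $V_i\cup P^+$, and of $\M_j/A_j$, on $V_i\cup P^-$. The two sides share only the ports.

\begin{definition}[Port Matroids]
For $T\subseteq V_i\cup P$, let
\[
f_i(T)=r_i(A_i\setminus T)+r_j(T\cup A_j)-r_j(A_j)+|T\cap P^+| .
\]
Let $\kappa_i=\min_{S\subseteq V_i}f_i(S)$. For $Z\subseteq P$, let $\rho_i(Z)=\min_{S\subseteq V_i}f_i(S\cup Z)-\kappa_i$.
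\end{definition}

The function $f_i$ is submodular, and adding a port to $T$ increases it by $0$ or $1$. Minimizing over $S$ preserves both properties. So $\rho_i$ is the rank function of a matroid $\cN_i$ on $P$. We put
\[
\kappa=\kappa_1+\kappa_2-|P^+|,\qquad \val(Z)=\kappa+\rho_1(Z)+\rho_2(Z)-|Z| .
\]
Changing $Z$ by one element changes $\val(Z)$ by at most one. We think of $Z$ as the set of ports whose membership in $I$ we reverse.

\begin{lemma}\label{lem:assemble}
Given $Z\subseteq P$, in $\tO(n^{1/3})$ rounds we can construct a set $Q\subseteq P$ and $O(D+|Z|)$-tight instances on $V_1$ and $V_2$ that satisfy item 2 of Theorem~\ref{thm:split} and $|Q|+\nu_1+\nu_2\ge\val(Z)$.
\end{lemma}

\begin{proof}
Let $Q_0=P^+\triangle Z$. The instance on $V_i$ has the matroids $(\M_i|A_i)/(P^+\setminus Z)$ and $\M_j/(A_j\cup Z)$, both restricted to $V_i$. These are the parts of $\M_i'/Q_0$ and $\M_j'/Q_0$ on $V_i$. Let $Q$ be the intersection of an $\M_1'$-basis of $Q_0$ and an $\M_2'$-basis of $Q_0$. Then item 2 holds. Writing $r_i'$ for the rank function of $\M_i'$, we also have
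\[
|Q|\ge r_1'(Q_0)+r_2'(Q_0)-|Q_0| .
\]
Here $r_j'(Q_0)=|P^+\setminus Z|+r_j(A_j\cup Z)-r_j(A_j)$. So Theorem~\ref{thm:edmonds} gives
\[
\nu_i=\kappa_i+\rho_i(Z)-|Z\cap P^+|-r_j'(Q_0).
\]
Adding these and using $|Q_0|=|P^+|+|Z|-2|Z\cap P^+|$, we get $|Q|+\nu_1+\nu_2\ge\val(Z)$.

As the known common independent set on $V_i$, take a maximal subset of $I\cap V_i$ that is independent in the second matroid. It is independent in the first because $I$ is independent in $\M_i$. Since $I$ is the disjoint union of $I\cap V_i$ and $I\cap A_j$, its size is at least
\[
|I|-r_j(A_j)-|Z|=|I\cap V_i|-g_j(A_j)-|Z| .
\]
The two matroids have ranks at most $|I\cap V_i|+g_i(A_i)+|Z|$ and $|I\cap V_i|+D$. Tightness now follows from Lemma~\ref{lem:separator}(2).
\end{proof}

There may be very many ports. We next show that a small random sample of them contains a good choice of $Z$. Sampling from a fractional solution was used in~\cite{CLS19}, and the union bound over pairs of flats is in the spirit of~\cite{Qua24}.

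\begin{lemma}\label{lem:sample}
Every common independent set of $\cN_1$ and $\cN_2$ has size at most $\nu-\kappa=O(D)$. Without further queries, we can sample a set $J\subseteq P$ such that, with high probability, $|J|\le m:=\Theta(KD^2/\delta)$ and $J$ contains a common independent set of size at least $\nu-\kappa-7\delta-\sigma_1-\sigma_2$.
\end{lemma}

\begin{proof}
A common independent set $Z$ has $\kappa+|Z|=\val(Z)\le\nu$, by Lemma~\ref{lem:assemble}. For $S\subseteq V_i$, bounding each rank below by the intersection with $I$ gives $f_i(S)\ge|I\cap V_i|+|P^+|-g_j(A_j)$. Hence $\kappa\ge|I|-10D$, and $\nu-\kappa\le11D$.

Let $\pi_e=|y_e-I(e)|$ for $e\in P$. By Lemma~\ref{lem:separator}(2), $\pi(P)=O(D)$. For $T=S\cup Z$ with $S\subseteq V_i$ and $Z\subseteq P$,
\[
f_i(T)\ \ge\ x_i(A_i\setminus T)+x_j(T\setminus A_j)-\sigma_j+|Z\cap P^+|\ \ge\ y(V_i)+y(P^+)+\pi(Z)-\sigma_j .
\]
Apply this to $Z_1$ on side 1 and to $Z_2$ on side 2, and note that $2y(P^+)-|P^+|=y(P)-\pi(P)$. For all $Z_1,Z_2\subseteq P$, we obtain
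\begin{equation}\label{eq:cover}
\kappa+\rho_1(Z_1)+\rho_2(Z_2)+\pi\bigl(P\setminus(Z_1\cup Z_2)\bigr)\ \ge\ y(E)-\sigma_1-\sigma_2\ \ge\ \nu-6\delta-\sigma_1-\sigma_2 .
\end{equation}

The solver gives us estimates with $\pi_e\le\tilde\pi_e\le\pi_e+1/N$. Put each port in $J$ independently with probability $\min\{1,KD\tilde\pi_e/\delta\}$. The bound on $|J|$ follows from a Chernoff bound.

Suppose $J$ contains no common independent set of the stated size. By Theorem~\ref{thm:edmonds}, $J$ is then covered by a flat $Z_1$ of $\cN_1$ and a flat $Z_2$ of $\cN_2$ whose ranks sum to less than that size. A flat is determined by a basis of it, so there are $N^{O(D)}$ such pairs. By~\eqref{eq:cover}, each pair leaves $\pi$-mass more than $\delta$ uncovered. So it covers $J$ with probability at most $\exp(-KD)$. A union bound finishes the proof.
\end{proof}

\subsection{Approximate Greedy Bases of the Port Matroids}\label{sec:oracle}

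We cannot query $\cN_i$ directly. However, when the prices of the ports are fixed, the dual of side $i$ computes a maximum-weight basis of $\cN_i$ approximately. Random tie-breaking, as in the isolation lemma~\cite{MVV87}, makes the fractional answer nearly integral.

\begin{lemma}\label{lem:oracle}
Let $a\in\{0,\dots,H\}^J$ and $0<\eta\le D$, with $H$ and $1/\eta$ at most $\poly(N)$. Let $S$ be the greedy basis of $\cN_i|J$ for the ordering by decreasing $a$, with ties broken at random by the algorithm. In $\tO\bigl((H+1)\,n\,m^{4/3}/\eta^2\bigr)$ rounds we can compute a set $\tilde S$ with $\E|\tilde S\triangle S|\le\eta$.
\end{lemma}

\begin{proof}
We form an instance on $V_i\cup J$. Its first matroid is $(\M_i|A_i)/(P^+\setminus J)$, with $J\cap P^-$ added as loops. Its second matroid is $\M_j/A_j$, restricted to $V_i\cup(J\cap P^-)$, with $J\cap P^+$ added as coloops. Its cut function is $f_i$ minus a constant. Take a maximal subset of $I\cap V_i$ that is independent in $\M_j/A_j$. As in Lemma~\ref{lem:assemble}, this makes the instance $O(m)$-tight. Below, $\hat f$, $F$, and $\Omega$ refer to this instance, with the new parameters
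\[
\Lambda=2K,\qquad \alpha=\frac{\eta}{32m},\qquad \beta=\frac{48\Lambda n}{\alpha\eta},\qquad R=(H+3)\beta .
\]

Let $\hat\rho(p)$ be the maximum weight of a basis of $\cN_i|J$. We claim that for all $p\in[0,R]^J$,
\begin{equation}\label{eq:partial}
\min_{w\in\Omega(p)}\hat f(w)=\hat\rho(p)+\text{a constant independent of }p .
\end{equation}
The inequality ``$\ge$'' holds threshold by threshold in~\eqref{eq:lovasz}. For the converse, let $U(Z)$ be the largest set $U\subseteq V_i$ that minimizes $f_i(U\cup Z)$. By submodularity, $U(Z)$ grows with $Z$. So the sets $U(\{p>t\})\cup\{p>t\}$, for $0\le t<R$, are nested. They are the level sets of a point of $\Omega(p)$, which attains equality.

Now set $p_e=\beta(a_e+1+u_e)$, where the $u_e$ are independent and uniform in $[0,1]$. Then $S$ is the greedy basis for $p$. Let $w^*$ minimize $F$ over $\Omega(p)$, and let $q$ be the restriction of $\nabla F(w^*)$ to $J$. Theorem~\ref{thm:solver} computes $q$ up to negligible error in $\tO(R\,m^{1/3})$ rounds. We output the set $\tilde S$ of coordinates where the estimate of $q$ exceeds $1/2$.

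By convexity, and by optimality of $w^*$ in the coordinates outside $J$, every $w'\in\Omega(p')$ satisfies $F(w')\ge F(w^*)+q\cdot(p'-p)$. With~\eqref{eq:partial} and Claim~\ref{clm:smooth}, this gives
\[
\hat\rho(p')\ \ge\ \hat\rho(p)+q\cdot(p'-p)-6\Lambda n\qquad\text{for all }p'\in[0,R]^J .
\]
Let $\chi\in\{\pm1\}^J$ be the sign vector of $q-S$. Take $p'=p+\alpha\beta\chi$, and let $S'$ be a greedy basis for $p'$. Since $\hat\rho(p')=p'(S')\le\hat\rho(p)+\alpha\beta\,\chi(S')$, we get $\chi\cdot(q-S')\le6\Lambda n/(\alpha\beta)=\eta/8$. Thus
\[
\|q-S\|_1\le\eta/8+|S\triangle S'| .
\]

An element $e$ lies in $S$ exactly when $p_e$ exceeds a threshold $t_e$ that depends only on the other weights. This threshold moves by at most $\alpha\beta$ when each of those weights does. So $e\in S\triangle S'$ implies $|p_e-t_e|\le2\alpha\beta$, which has probability at most $4\alpha$. Hence $\E\|q-S\|_1\le\eta/4$. Each element of $\tilde S\triangle S$ contributes at least $1/2$, up to negligible error, to this norm. The lemma follows.
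\end{proof}

\subsection{An Auction That Tolerates Errors}

We now run a variant of the auction of~\cite{FZ95,SI95,BT25} on $\cN_1|J$ and $\cN_2|J$. Put
\[
\Gamma=\lceil m/\delta\rceil,\qquad t_{\max}=\lceil2\Gamma m/\delta\rceil+1,\qquad \eta=\delta/(2t_{\max}).
\]

\begin{algorithm}[H]
\caption{PortAuction$(J)$}\label{alg:auction}
$a_1\gets\Gamma\one$, $a_2\gets0$, and $\Pi_1,\Pi_2\gets\emptyset$.\\
\While{true}{
 For $i=1,2$, apply Lemma~\ref{lem:oracle} to $\cN_i$ with priorities $2a_i+\Pi_i$, and let $\tilde S_i$ be the part of its output that lies in $\{a_i>0\}$.\\
 \lIf{$|\tilde S_1\setminus\tilde S_2|\le\delta$}{\Return $Z=\tilde S_1\cap\tilde S_2$}
 $W_2\gets\{e\in\tilde S_1\setminus\tilde S_2:\ a_1(e)+a_2(e)=\Gamma\}$ and $W_1\gets(\tilde S_1\setminus\tilde S_2)\setminus W_2$.\\
 Subtract one from $a_1$ on $W_1$, and add one to $a_2$ on $W_2$.\\
 $\Pi_1\gets\tilde S_1\setminus W_1$ and $\Pi_2\gets\tilde S_2\cup W_2$.
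}
\end{algorithm}

In each iteration, let $S_i$ be the part of the exact greedy basis of Lemma~\ref{lem:oracle} that lies in $\{a_i>0\}$. Thus $S_i$ is a basis of $\{a_i>0\}$ of maximum $a_i$-weight. Among such bases, it has the most elements in $\Pi_i$. The \emph{error} of the iteration is $|\tilde S_1\triangle S_1|+|\tilde S_2\triangle S_2|$, and $\Err$ denotes the sum of all errors.

\begin{lemma}\label{lem:auction}
Algorithm~\ref{alg:auction} stops within $t_{\max}$ iterations, and $\E[\Err]\le\delta$. If $Z^*$ is a largest common independent subset of $J$, then
\[
\val(Z)\ge\kappa+|Z^*|-2\delta-4\,\Err\qquad\text{and}\qquad |Z|\le|Z^*|+\Err .
\]
\end{lemma}

\begin{proof}
At all times $a_1(e)+a_2(e)\in\{\Gamma,\Gamma+1\}$. An element is updated only while $a_1(e)>0$. So all weights stay in $[0,\Gamma]$, and each element is updated at most $2\Gamma$ times. Every iteration but the last makes more than $\delta$ updates. This bounds the number of iterations, and the bound on $\E[\Err]$ follows from Lemma~\ref{lem:oracle}.

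Next we show that $\tilde S_2\setminus\tilde S_1$ stays small. It is empty in the first iteration. Consider two consecutive iterations, and mark the sets of the second with primes. Order the elements by $a_i$, with a fixed tie-breaking rule that favors $S_i$, so that the greedy algorithm on $\{a_i>0\}$ returns $S_i$.

When $a_1$ is lowered on $W_1$, the other elements only lose predecessors. So some optimal basis for the new $a_1$ contains $S_1\setminus W_1$. When $a_2$ is raised on $W_2$, the other elements only gain predecessors. So some optimal basis for the new $a_2$ lies inside $S_2\cup W_2$. Let $\Pi_1=\tilde S_1\setminus W_1$ and $\Pi_2=\tilde S_2\cup W_2$ be the updated sets. Since $S_i'$ maximizes the overlap with $\Pi_i$ among optimal bases, which all have the same size,
\[
|\Pi_1\setminus S_1'|\le|\tilde S_1\setminus S_1|,\qquad |S_2'\setminus\Pi_2|\le|S_2\setminus\tilde S_2| .
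\]
Also $\Pi_2\setminus\Pi_1=\tilde S_2\setminus\tilde S_1$. Hence $|\tilde S_2'\setminus\tilde S_1'|$ exceeds $|\tilde S_2\setminus\tilde S_1|$ by at most the errors of the two iterations. In the last iteration, we therefore have $|\tilde S_2\setminus\tilde S_1|\le2\,\Err$ and $|S_1\triangle S_2|\le\delta+3\,\Err$.

In that iteration,
\[
\Gamma|Z^*|\le a_1(Z^*)+a_2(Z^*)\le a_1(S_1)+a_2(S_2)\le(\Gamma+1)|S_1\cap S_2|+\Gamma|S_1\triangle S_2| .
\]
As $|S_1\cap S_2|/\Gamma\le\delta$, the common independent set $S_1\cap S_2$ has size at least $|Z^*|-2\delta-3\,\Err$. The output $Z$ differs from it in at most $\Err$ elements, which gives both bounds.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:split}}

\begin{proof}
We find the separator, sample $J$, run Algorithm~\ref{alg:auction}, and apply Lemma~\ref{lem:assemble} to its output $Z$. Apart from events of negligible probability, Lemmas~\ref{lem:assemble}, \ref{lem:sample}, and~\ref{lem:auction} give
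\[
\nu-(|Q|+\nu_1+\nu_2)\ \le\ 9\delta+\sigma_1+\sigma_2+4\,\Err .
\]
The right side is nonnegative and has expectation $O(\delta)=O(\eps^2D/C)$. For $C$ large enough, Markov's inequality makes it at most $\eps D$ with probability at least $1-\eps/2$. In that event $\Err\le D$. So $|Z|=O(D)$, and both new instances are $O(D)$-tight.

The quantities $D/\delta$, $m/D$, $D/\eta$, $\Gamma$, and $t_{\max}$ are all at most $\poly(K/\eps)$, and the auction uses $H=2\Gamma+1$. Hence we make $\poly(K/\eps)$ calls to Theorem~\ref{thm:solver}, each with price range $\poly(K/\eps)\cdot n/D$ and tightness $\poly(K/\eps)\cdot D$. We also compute a constant number of bases, in $\tO(n^{1/3})\le\tO(nD^{-2/3})$ rounds. This gives the stated round bound.
\end{proof}

\section{An Algorithm with $\tO(n^{3/5})$ Round Complexity}\label{sec:main}

We now assemble the algorithm. Let $h$ be the least power of two that is at least $\log^5N$, and put $\eps=1/(4h\,c_0^{\log_2h})$. Both $h$ and $1/\eps$ are polylogarithmic in $N$. We cut off each subroutine when it reaches its stated round bound, and we discard a trial in which this happens.

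\begin{algorithm}[H]
\caption{Intersect$(\M_1,\M_2)$, on $n$ elements}\label{alg:main}
$I\gets\emptyset$.\\
\If{$n>h$}{
\For{each power of two $d\in[n^{3/5},n]$, in decreasing order}{
 \For{$K$ trials}{
  Truncate $\M_1$ and $\M_2$ to rank $|I|+d$, for this trial only.\\
  Starting from this $d$-tight instance, apply Theorem~\ref{thm:split} for $\log_2h$ levels, splitting all instances of a level in parallel.\\
  Call Intersect on the $h$ resulting instances in parallel.\\
  Let $I'$ be the union of their solutions and of all the sets $Q$.\\
  \lIf{$I'$ is a common independent set and $|I'|>|I|$}{$I\gets I'$}
 }
}
}
Apply Fact~\ref{fact:augment} until $I$ is maximum, and return $I$.\label{line:augment}
\end{algorithm}

\begin{claim}\label{clm:trial}
Assume that the recursive calls return optimal solutions with high probability. A trial takes $\tO(n^{3/5})$ rounds outside these calls. If $\nu-|I|\ge d$, then with probability at least $1/2$ it increases $|I|$ by at least $3d/4$.
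\end{claim}

\begin{proof}
Every instance on at most $n$ elements is $n$-tight. So at level $k$ we may apply Theorem~\ref{thm:split} with $D=\min\{n,c_0^kd\}$. Since $D\ge d\ge n^{3/5}\ge\sqrt n$, each level takes $\tO(nd^{-2/3})\le\tO(n^{3/5})$ rounds.

If $\nu-|I|\ge d$, the truncated instance has optimum $|I|+d$. There are fewer than $h$ splits, so all of them succeed with probability at least $3/4$. Their total loss is then at most $h\cdot\eps\cdot c_0^{\log_2h}d=d/4$. Thus $I'$ is a common independent set of size at least $|I|+3d/4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We claim that $\nu-|I|<2d$ when the trials for $d$ begin. This is clear for the first value of $d$. By Claim~\ref{clm:trial}, two successful trials bring $\nu-|I|$ below $d$. This happens within $K$ trials with high probability, which proves the claim for the next value. So Line~\ref{line:augment} takes $O(n^{3/5})$ rounds when $n>h$, and at most $h+1$ rounds otherwise.

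Let $\mathcal T(n)$ bound the number of rounds on at most $n$ elements. There are $O(\log^2N)$ trials, and each recursive call has at most $n/h$ elements. Hence
\[
\mathcal T(n)\le\tO(n^{3/5})+O(\log^2N)\cdot\mathcal T(n/h).
\]
By the choice of $h$, we have $O(\log^2N)\cdot h^{-3/5}\le1/2$. So $\mathcal T(n)=\tO(n^{3/5})$.

The recursion has depth at most $\log N/\log h$, and each call makes $O(h\log^2N)\le h^2$ further calls. So there are $\poly(N)$ calls in total, and a union bound covers all the high-probability events. Calls that run at the same time have disjoint ground sets, and each makes $\poly(N)$ queries per round. Thus every round contains $\poly(N)$ queries.
\end{proof}

\begin{remark}\label{rem:gamma}
The exponent $1/3$ enters only through Theorem~\ref{thm:basis}. Suppose instead that bases can be found in $\tO(n^\gamma)$ rounds, for some $\gamma\le1$. Then Theorem~\ref{thm:solver} takes $\tO(RD^\gamma)$ rounds, and a split takes $\tO(nD^{\gamma-1})$ rounds. Stopping the outer loop at $d=n^{1/(2-\gamma)}\ge\sqrt n$ gives $\tO(n^{1/(2-\gamma)})$ rounds in total.
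\end{remark}

\end{document}
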